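\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rema}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Art}{\mathrm{Art}}
\newcommand{\bk}{\overline{k}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ow}{\mathcal{O}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MW}{\mathbf{K}^{\mathrm{MW}}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bH}{\mathbf{H}}

\title{Microlocal $\varepsilon$-factors in higher dimensions}
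\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\F$ be an $\ell$-adic sheaf on a smooth variety over a perfect field of characteristic $p>0$. To every $1$-form, closed or not, which avoids the singular support of $\F$ outside a proper $k$-subscheme, we attach a canonical local $\varepsilon$-factor, defined modulo roots of unity of $p$-power order. On a projective variety, the product of these factors is the global $\varepsilon$-factor. Canonical factors of this kind were known only modulo all roots of unity. We also prove that the remaining ambiguity is optimal: no homotopy invariant theory of local factors exists with a smaller one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Let $k$ be a perfect field of characteristic $p>0$, with algebraic closure $\bk$ and absolute Galois group $G_k$. Let $\ell\neq p$ be a prime. Let $\Lambda$ be a finite extension of $\mathbb{F}_\ell$, or the ring of integers of a finite extension of $\mathbb{Q}_\ell$, containing a primitive $p$-th root of unity. For a proper $k$-scheme $X$ and an object $\F$ of $D^b_c(X,\Lambda)$, we study the character
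$$
\varepsilon(X,\F)=\det R\Gamma(X_{\bk},\F)^{-1} : G_k\rightarrow\Lambda^\times .
$$
On a curve, a rational $1$-form splits this character into canonical local factors. This is due to Laumon \cite{La} over a finite field, and to Yasuda \cite{Ya} and Guignard \cite{Gu1} in general. In any dimension, Guignard (\cite{Gu2}, 1.2) wrote $\varepsilon(X,\F)$ as a finite product of contributions of closed points. These contributions are not canonical: they depend on global choices of Chow covers, projective embeddings and pencils.

For constructible sheaves on a real analytic manifold, Beilinson \cite{Be1} showed that a $1$-form avoiding the micro-support is the only choice needed, and he asked for an $\ell$-adic counterpart (\cite{Be1}, 0.2; see also \cite{YZ}). The de Rham counterpart is due to Patel \cite{Pa}. In the $\ell$-adic setting, the tame case was studied by Saito \cite{Sa1}, and twist formulas were proved in \cite{UYZ}. The closest general result is the theory of epsilon cycles of Takeuchi \cite{Ta2}, over the perfection of a finitely generated field. It computes $\varepsilon(X,\F)$ from the singular support $SS(\F)$ modulo \emph{all} roots of unity, and thus says nothing when $\Lambda$ is finite. The problem of recovering the roots of unity is raised in \cite{Ta3}, where the local factors of the constant sheaf are computed.

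Let us call \emph{microlocal datum} a quadruple $(X,\F,Z,\omega)$, where $X$ is a smooth $k$-scheme, $\F$ is an object of $D^b_c(X,\Lambda)$, $Z\subset X$ is a closed subset which is proper over $k$, and $\omega$ is a $1$-form on $X\setminus Z$ whose graph does not meet $SS(\F)$. The form may have poles along $Z$, and it need not be closed. We write $\mu_{p^\infty}$ for the group of roots of unity of $p$-power order. Our main result is the following:

\begin{teo}\label{main} To the isomorphism class of each microlocal datum is canonically attached a character
$$
\varepsilon_Z(\F,\omega) : G_k\rightarrow\Lambda^\times/\mu_{p^\infty},
$$
with the following properties.
\begin{enumerate}
\item \emph{(Locality)} If $u:X'\rightarrow X$ is \'etale and induces an isomorphism $u^{-1}(Z)\rightarrow Z$, then $\varepsilon_{u^{-1}(Z)}(u^*\F,u^*\omega)=\varepsilon_Z(\F,\omega)$. If $Z=Z_1\sqcup Z_2$, then $\varepsilon_Z=\varepsilon_{Z_1}\varepsilon_{Z_2}$, each factor being computed on the complement of the other piece.
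\item \emph{(Homotopy invariance)} If $(\omega_t)$ is a section of $T^*X\setminus SS(\F)$ over $(X\setminus Z)\times\Aff^1$, then $\varepsilon_Z(\F,\omega_0)=\varepsilon_Z(\F,\omega_1)$.
\item \emph{(Product formula)} If $X$ is projective and the $Z_i$ are the connected components of $Z$, then
$$
\varepsilon(X,\F)=\prod_i\varepsilon_{Z_i}(\F,\omega) \pmod{\mu_{p^\infty}}.
$$
\item \emph{(Milnor formula)} If $Z$ is a closed point $x$ and $\omega=df$ for a function $f$ on $X$, then
$$
\varepsilon_x(\F,df)=\det\left(\Ind_{G_{k(x)}}^{G_k}\Art\, R\Phi_f(\F)_x\right) \pmod{\mu_{p^\infty}},
$$
where $\Art$ is the refined Artin conductor of \cite{Gu2}, cf. \ref{defe}.
\end{enumerate}
\end{teo}

This is proved in Section \ref{prf}. A singular projective scheme is handled by embedding it in a projective space. The group $\Lambda^\times/\mu_{p^\infty}$ is the prime-to-$p$ direct factor of $\Lambda^\times$. Hence (3) is an exact equality in $\Lambda^\times$ whenever $\F$ is defined over $\mathbb{Z}_\ell$ or $\mathbb{F}_\ell$ and $\ell\not\equiv 1 \pmod p$.

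All the factors $\varepsilon_Z(\F,\omega)$ are obtained from a single class $\E(\F)$ on $T^*X$, supported on $SS(\F)$ and characterized by the Milnor formula. We construct it in families in Theorem \ref{class}.

\subsection{} One would like to have Theorem \ref{main} with values in $\Lambda^\times$ itself. This is impossible, even if the Milnor formula is given up, and $\mu_{p^\infty}$ is exactly the subgroup which has to be killed:

\begin{teo}\label{nogo} Let $k$ be a sufficiently large finite field of characteristic $p$. Let $R$ be $\overline{\mathbb{F}}_\ell$ or $\overline{\mathbb{Z}}_\ell$, and let $H$ be a subgroup of $R^\times$. Assume given an element $\epsilon_Z(\F,\omega)$ of $R^\times/H$ for each isomorphism class of microlocal data on surfaces over $k$, with coefficients in any $\Lambda\subset R$. Assume that these elements satisfy \ref{main}(1), \ref{main}(2), and the product formula modulo $H$ for the value of $\varepsilon(X,\F)$ at the Frobenius. Then $H$ contains $\mu_{p^\infty}(R)$.
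\end{teo}

\subsection{} Theorem \ref{main} also yields a product over closed points, as in (\cite{Gu2}, 1.2), in which no iteration of vanishing cycles occurs: all terms come from a single rational function. If $L$ is a line bundle and $p$ divides $N$, then a section $s$ of $L^N$ has a differential $ds$, which is a section of $\Omega^1\otimes L^N$.

\begin{teo}\label{single} Let $X$ be a smooth projective $k$-scheme and let $\F$ be an object of $D^b_c(X,\Lambda)$. Let $A$ be a finite quotient of $\Lambda^\times$ of order prime to $p$, and let $N>0$ be a multiple of $2p|A|$. Let $s$ and $\sigma$ be sections of $L^N$ and $L$, for some line bundle $L$. Assume that the set $\Sigma$ of points where $ds$ lies in $SS(\F)\otimes L^N$ is finite, and that $\sigma$ does not vanish on $\Sigma$. Then, with $f=s/\sigma^N$, we have
$$
\varepsilon(X,\F)=\prod_{x\in\Sigma}\det\left(\Ind_{G_{k(x)}}^{G_k}\Art\, R\Phi_f(\F)_x\right)
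$$
as characters with values in $A$.
\end{teo}

When $L$ is very ample, a dimension count shows that a general pair $(s,\sigma)$ satisfies the assumptions.

\subsection{} Let us say what is not proved here. Unlike (\cite{Gu2}, 1.2), our product formula does not cover non projective proper schemes; for the Euler characteristic, see \cite{Ab} and \cite{SXY}. We construct characters, and not functors or lines. Finally, Theorem \ref{nogo} does not exclude an exact theory which is not homotopy invariant. For $p=2$ such a theory cannot satisfy the Milnor formula: over $\mathbb{F}_2$, the functions $xy$ and $xy+x^2+y^2$ have the same differential, but their local factors differ by a sign \cite{Ta3}. For odd $p$ we leave this question open.

\subsection{} The paper is organized as follows. In Section \ref{prel} we introduce a cohomology theory which records ranks and determinants. It is built from Milnor--Witt $K$-theory in order to keep track of signs, as is suggested by the bilinear forms of \cite{Ta3}. Section \ref{van} recalls the properties of vanishing cycles that we use, the main one being Takeuchi's continuity theorem.

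In Section \ref{cl} we construct $\E(\F)$. The use of a universal family of test functions goes back to Deligne, and is the method of \cite{Sa2} and \cite{Ta2}. In \cite{Ta2}, continuity makes the local factors constant modulo torsion. Here we let them vary, and we read continuity as a cocycle condition in a Gersten complex.

In Section \ref{prf} we localize $\E(\F)$ by means of a $1$-form, following \cite{Be1} and \cite{Pa}, and we prove the product formula by combining a pencil, as in \cite{Gu2}, with a deformation to the normal cone. Theorems \ref{single} and \ref{nogo} are proved in Sections \ref{prf2} and \ref{prf3}.

\subsection{Conventions and notation} Smooth schemes are separated, of finite type and equidimensional. We fix a non trivial character $\psi:\mathbb{F}_p\rightarrow\Lambda^\times$. The singular support is that of \cite{Be2}; for $\ell$-adic coefficients, we take that of the reduction modulo the maximal ideal. We use the following results of \cite{Be2}. The set $SS(\F)$ is closed, conical, of dimension at most $\dim X$, and commutes with extension of the base field. An $SS(\F)$-transversal morphism from $X$ is universally locally acyclic. One has $SS(h^*\F)\subset h^\circ SS(\F)$ if $h$ is an $SS(\F)$-transversal morphism to $X$, and $SS(Rg_*\F)\subset g_\circ SS(\F)$ if $g$ is proper.

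Until the end of Section \ref{prf2}, we fix a finite continuous quotient $A$ of $\Lambda^\times$, of order prime to $p$.

\section{Preliminaries \label{prel}}

\subsection{} For a connected scheme $S$ we set
$$
M(S)=\mathbb{Z}[1/p]\times H^1(S,A).
$$
This is a ring, with $(m,\chi)+(m',\chi')=(m+m',\chi\chi')$ and $(m,\chi)(m',\chi')=(mm',\chi^{m'}\chi'^m)$. A lisse complex $V$ on $S$ has a class $[V]=(\rk V,\det V)$, which is additive in triangles and multiplicative in tensor products. For a finite separable extension $K'/K$ we set
$$
\Tr_{K'/K}(m,\chi)=\left([K':K]m,\ \delta_{K'/K}^m\cdot(\chi\circ\mathrm{ver})\right),
$$
where $\delta_{K'/K}$ is the signature character and $\mathrm{ver}$ is the transfer. Thus $\Tr[V]=[\Ind V]$.

\subsection{} Let $\MW_*$ be the Milnor--Witt $K$-theory sheaves \cite{Mo}. They form the unit of the abelian tensor category of homotopy modules, which is the heart of the homotopy $t$-structure on $SH(k)$. The sheaves $\bH_n$ associated to $H^{n+1}_{\mathrm{\acute et}}(-,A(n))$ form a homotopy module on which the Hopf element $\eta$ acts by zero \cite{Deg}. Let $\iota\in\bH_{-1}(k)=H^0(k,A(-1))$ be the element given by $\mu_2\rightarrow A$ if $p$ is odd, and let $\iota=0$ if $p=2$. For a unit $a$, the product $\kappa_a=\iota[a]$ is the quadratic Kummer character of $a$, with values in $A$; it is trivial if $p=2$.

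We consider $\MW_*\oplus\bH_*$ as a commutative ring, with $\bH_*$ as an ideal of square zero, and we set
$$
\bM=\left((\MW_*\oplus\bH_*)/(\eta-\iota)\right)[1/p].
$$
This is a commutative ring in homotopy modules, hence in $SH(k)$.

\begin{lem} For any field $K$ over $k$, we have $\bM_0(K)=M(K)$ and $\bM_{-1}(K)=H^0(K,A(-1))$. The transfer on $\bM_0$ for a finite separable extension is $\Tr$.
\end{lem}

We have $\MW_0(K)=GW(K)$. The group $\MW_1(K)$ is generated by the symbols $[a]$, and $\eta[a]=\langle a\rangle-1$. Hence $\bM_0(K)$ is obtained from $GW(K)\oplus H^1(K,A)$ by imposing $\langle a\rangle=1+\kappa_a$ and inverting $p$. The map $(q,\chi)\mapsto(\rk\, q,\kappa_{\det q}\chi)$ identifies it with $M(K)$. Next, multiplication by $\eta$ maps $GW(K)$ onto $\MW_{-1}(K)=W(K)$. Its kernel is generated by $h=1+\langle-1\rangle$, and $h\iota=2\iota=0$. This gives $\bM_{-1}(K)$. Finally, the transfer is the corestriction on $H^1(K',A)$, and it sends $1$ to the trace form (\cite{Ho}, 1.9). For odd $p$, the Kummer character of the determinant of this form is $\delta_{K'/K}$. For $p=2$ both characters are trivial in $A$.

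\subsection{\label{formal}} Let $Y$ be smooth over a field containing $k$, and let $V$ be a vector bundle of rank $n$ on $Y$. Let $\Gamma(Y,V)$ be the spectrum of maps from $1_Y$ to the Thom twist $\Sigma^V\bM_Y$ in $SH(Y)$. For a closed subset $Z$, we set
$$
H_Z(Y,V)=\pi_0\,\fib\left(\Gamma(Y,V)\rightarrow\Gamma(Y\setminus Z,V)\right)=H^n_Z(Y,\bM_n(\det V)).
$$
We omit pullbacks of vector bundles from the notation. We use the following standard properties.

(a) These groups are contravariant and have products. They satisfy Nisnevich excision. The spectra $\Gamma$ are invariant under pullback to a torsor under a vector bundle.

(b) (\cite{DJK}) Let $g:Y\rightarrow Y'$ be a morphism of smooth schemes, proper on $Z$, with virtual tangent bundle $T_g$. There is a pushforward
$$
g_*:H_Z(Y,T_g+V')\rightarrow H_{g(Z)}(Y',V').
$$
It is compatible with composition, external products, Tor-independent base change and localization sequences. For a closed point $x$ of a smooth scheme $Y$ over a perfect field $K$, purity gives $H_x(Y,T_Y)=M(k(x))$, and the pushforward to $\Spec K$ is $\Tr_{k(x)/K}$.

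(c) (\cite{Mo}, Ch. 5; \cite{Fe}) If $Z$ has codimension at least $n$, the Gersten resolution gives an exact sequence
$$
0\rightarrow H_Z(Y,V)\rightarrow\bigoplus_z H_z(\Spec\,\Ow_{Y,z},V)\xrightarrow{\partial}\bigoplus_w H^0(k(w),A(-1)),
$$
where $z$ and $w$ run over the points of $Z$ of codimension $n$ and $n+1$ in $Y$. In particular, these groups form a Zariski sheaf on $Y$. For connected $S$ we obtain $H_S(S,0)=M(S)\subset M(k(S))$. Moreover $M(\Aff^1_k)=M(k)$.

(d) (\cite{EK}, \S2.1) Since $p$ is invertible in $\bM$, pullback in cohomology and pushforward in Borel--Moore homology along a universal homeomorphism are isomorphisms.

\begin{prop}\label{crit} Let $B$ be a smooth connected $k$-scheme, and let $K$ be the perfect closure of its function field. Let $Y\rightarrow B$ be smooth of relative dimension $n$, and let $W\subset Y$ be closed with $\dim W\leq\dim B$. Consider the restriction
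$$
\rho: H_W(Y,T_{Y/B})\rightarrow\bigoplus_{x\in W_K}M(k(x)).
$$
\begin{enumerate}
\item If each component of $W$ of dimension $\dim B$ dominates $B$, then $\rho$ is injective.
\item Assume that $W\rightarrow B$ is quasi-finite outside a closed subset of dimension at most $\dim B-2$. Let $(m_x)$ be a family with the following property: for each connected \'etale $B$-scheme $B'$ and each open subset $W'$ of $W_{B'}$ which is finite over $B'$, the sum of the traces of the $m_x$ over the generic fiber of $W'$ belongs to $M(B')$. Then $(m_x)$ is in the image of $\rho$.
\end{enumerate}
\end{prop}

In both cases, the points of $W$ of codimension $n$ in $Y$ are exactly those of the finite generic fiber of $W$. By \ref{formal}(d) and (b), the target of $\rho$ is the middle term of \ref{formal}(c). This proves (1).

For (2), let $w\in W$ have codimension $n+1$ in $Y$. Then $W\rightarrow B$ is quasi-finite at $w$, so the image $v$ of $w$ has codimension $1$. By \'etale localization of quasi-finite morphisms, we can find $B'$ and $W'$ as in the statement, and a point $v'$ of $B'$ above $v$, such that $W'$ has a single point $w'$ above $v'$, this point lies above $w$, and $k(w')/k(v')$ is purely inseparable. The pushforward of $\partial_{w'}(m)$ to $v'$ is the residue at $v'$ of the sum of the traces, which vanishes by assumption. Hence $\partial_{w'}(m)=0$ by \ref{formal}(d). Since $H^0(k(w),A(-1))$ injects into $H^0(k(w'),A(-1))$, we get $\partial_w(m)=0$, as required.

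\section{Vanishing cycles and their $\varepsilon$-factors \label{van}}

\subsection{\label{defe}} Let $K$ be a perfect field over $k$, and let $V$ be a Galois representation of the henselian local field of $\Aff^1_K$ at $0$. Let $\widetilde{V}$ be its Gabber--Katz extension to $\mathbb{G}_m$. The refined Artin conductor is
$$
\Art(V)=H^1_c(\mathbb{G}_{m,\overline K},\widetilde{V}\otimes\Lc_\psi\{-t\}).
$$
This functor is exact, and $\Art(\Lambda)=\Lambda$. Its rank is the total dimension of $V$, and its determinant is the local $\varepsilon$-factor of $V$ for the form $dt$ (\cite{Gu2}, 4.13--4.15).

Let $X$ be smooth over $K$, let $x$ be a closed point, and let $f$ be a function which is locally acyclic relatively to $\F$ on a punctured neighbourhood of $x$. Extending scalars to $k(x)$ and translating $f$ so that $f(x)=0$, we set
$$
e_x(\F,f)=-\left[\Art\, R\Phi_f(\F)_x\right]\in M(k(x)).
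$$
This is additive in $\F$, \'etale local, and compatible with extensions of perfect fields. It vanishes if $f$ is locally acyclic at $x$. If $X$ is a point, it equals $[\F]$. We use four known results.

\subsection{\label{proper}} Let $g:Y\rightarrow X$ be proper, and let $fg$ be locally acyclic relatively to $\G$ outside a finite set. By proper base change (\cite{Gu2}, 3.8), we have
$$
e_x(Rg_*\G,f)=\sum_{y\mapsto x}\Tr_{k(y)/k(x)}\,e_y(\G,fg).
$$

\subsection{\label{cont}} Let $B$ be smooth and connected over a perfect field. Let $Y\rightarrow B$ be smooth, let $W\subset Y$ be closed and finite over $B$, and let $f$ be a function on $Y$. Assume that $Y\rightarrow B$ and $f:Y\setminus W\rightarrow\Aff^1_B$ are universally locally acyclic relatively to $\F$. Then there is an element of $M(B)$ whose pullback along any point $b:\Spec K\rightarrow B$, with $K$ perfect, equals
$$
\sum_{x\in W_b}\Tr_{k(x)/K}\,e_x(\F_b,f_b).
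$$
For the rank this is (\cite{Sa2}, 2.16). For the determinant it is Takeuchi's continuity theorem (\cite{Ta1}, \S4; see also \cite{Ta2}, \S3), applied to a finite quotient ring of $\Lambda$ through which $\Lambda^\times\rightarrow A$ factors.

\subsection{\label{ts}} Let $x_i$ be a rational point of $X_i$, for $i=1,2$, such that the graph of $df_i$ avoids $SS(\F_i)$ on a punctured neighbourhood of $x_i$. Then
$$
e_{(x_1,x_2)}(\F_1\boxtimes\F_2,f_1+f_2)=e_{x_1}(\F_1,f_1)\,e_{x_2}(\F_2,f_2).
$$
This is the Thom--Sebastiani formula for $\varepsilon$-factors, cf. (\cite{Ta2}, \S3). It combines Illusie's theorem (\cite{Il}, 4.5) with two properties of the local Fourier transform: it turns convolutions into tensor products (\cite{La}, 2.7.2.2), and its rank and determinant compute the total dimension and the local $\varepsilon$-factor (\cite{La}, \cite{Ya}).

\subsection{\label{line}} Let $\mathcal{H}$ be an object of $D^b_c(\PP^1_k,\Lambda)$ which is lisse near $\infty$. The Grothendieck--Ogg--Shafarevich formula and the product formula for the form $dt$ (\cite{Gu2}, 5.1) give
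$$
[R\Gamma(\PP^1_{\bk},\mathcal{H})]=\sum_{s\in|\Aff^1_k|}\Tr_{k(s)/k}\,e_s(\mathcal{H},t)+[\mathcal{H}_\infty]\cdot[R\Gamma(\PP^1_{\bk},\Lambda)].
$$

\section{The $\varepsilon$-class \label{cl}}

Throughout this section, $S$ is a smooth $k$-scheme and $X\rightarrow S$ is smooth of relative dimension $n$. We write $T$ and $T^*$ for its relative tangent and cotangent bundles.

\begin{defi} Let $\F$ be an object of $D^b_c(X,\Lambda)$, and let $C\subset T^*$ be a closed conical subset whose fibers over $S$ have dimension at most $n$. The pair $(\F,C)$ is \emph{admissible} if the projection $T^*X\rightarrow T^*$ maps $SS(\F)$ into $C$ and kills no nonzero element of $SS(\F)$.
\end{defi}

For $S=\Spec\, k$, the pair $(\F,SS(\F))$ is admissible. Let $(\F,C)$ be admissible. Then $X\rightarrow S$ is $SS(\F)$-transversal, and so is $f:X\rightarrow\Aff^1_S$ wherever the relative differential $df$ avoids $C$. These morphisms are thus universally locally acyclic. For any morphism $S'\rightarrow S$ of smooth schemes, the projection $X_{S'}\rightarrow X$ is $SS(\F)$-transversal. Hence admissibility is stable under such base changes, and also under extensions of the perfect base field.

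A \emph{test} consists of a point $\Spec K\rightarrow S$ with $K$ perfect, an \'etale $X_K$-scheme $U$, a function $f$ on $U$, and an isolated point $x$ of $(df)^{-1}(C)$. For $\alpha$ in $H_C(T^*,T)$, we denote by $(\alpha,df)_x$ the component of $(df)^*\alpha$ in $H_x(U,T_U)=M(k(x))$.

\begin{teo}\label{class} For any admissible pair $(\F,C)$, there is a unique class $\E(\F)$ in $H_C(T^*,T)$ such that
\begin{equation}\label{milnor}
(\E(\F),df)_x=e_x(\F,f)
\end{equation}
for every test.
\end{teo}

By \ref{formal}(c), we may assume that $X$ and $S$ are affine and that $S$ is connected. The proof occupies \ref{univ} to \ref{endproof}.

\subsection{\label{univ}} Let $P$ be a finite dimensional $k$-vector space with a linear map to $\Gamma(X,\Ow_X)$. We also regard $P$ as an affine space. We set $B=S\times P$, and we consider
$$
\tau:X\times P\rightarrow T^*,\quad (x,f)\mapsto df(x),\qquad W=\tau^{-1}(C).
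$$
Let $f_P$ be the tautological function on the fiber of $X\times P\rightarrow B$ over the perfect closure of $k(B)$.

Assume that $\tau$ is a surjection of vector bundles. Then $\dim W\leq\dim B$, and $\tau^*$ identifies $H_C(T^*,T)$ with $H_W(X\times P,T)$. We say that $P$ is \emph{sufficient} if moreover each component of $W$ of dimension $\dim B$ dominates $B$. In that case, by \ref{crit}(1), a class $\alpha$ is determined by the elements $(\alpha,df_P)_x$. Sufficiency is preserved by \'etale pullback.

We say that $P$ is \emph{ample} if, for any set of at most three geometric points $x_i$ in a geometric fiber of $X\rightarrow S$, the differentials of the elements of $P$ span $\bigoplus_i T^*_{x_i}$. For instance, the polynomials of degree at most $5$ in an affine embedding of $X$ form an ample space.

\begin{lem}\label{codim} If $P$ is ample, then $W\rightarrow B$ is quasi-finite outside a closed subset of dimension at most $\dim B-2$. In particular, $P$ is sufficient.
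\end{lem}

Let $J\subset W\times_BW\times_BW$ be the set of triples of pairwise distinct points. It maps to $C\times_SC\times_SC$, which has dimension at most $\dim S+3n$. By ampleness, the nonempty fibers of this map have dimension $\dim P-3n$. Hence $\dim J\leq\dim B$. On the other hand, the first projection $J\rightarrow W$ has fibers of dimension at least $2$ above the locus where $W\rightarrow B$ is not quasi-finite. The lemma follows.

\subsection{\label{step1}} Let $P$ be ample. The pullback of $(\F,C)$ to $X\times P\rightarrow B$ is admissible. By \ref{cont}, the family $(e_x(\F,f_P))_x$ therefore satisfies the condition in \ref{crit}(2). We obtain a unique class $\E_P$ in $H_C(T^*,T)$ which satisfies \eqref{milnor} for $f_P$. This already proves the uniqueness in Theorem \ref{class}.

We claim that $\E_P$ satisfies \eqref{milnor} for each test with $U=X_K$ and $f\in P\otimes K$. Extending $K$, we may assume that $x$ is rational. The test defines a rational point $b$ of $B_K$, and $x$ is isolated in $W_b$. Choose a connected \'etale neighbourhood $B'$ of $b$ in $B_K$, and an open subset $W'$ of $W_{B'}$ which is finite over $B'$ and whose fiber at $b$ is $\{x\}$. The pushforward to $B'$ of the part of $\tau^*\E_P$ supported on $W'$ is an element of $M(B')$. A second element of $M(B')$ is provided by \ref{cont}. They agree at the generic point by the construction of $\E_P$, so they are equal. By base change, their values at $b$ are the two sides of \eqref{milnor}.

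\subsection{\label{endproof}} Consider now an arbitrary test, with $U$ affine. Choose an ample space $P'$ for $U$ over $K$ which contains $f$ and the image of $P$, and let $\E_{P'}$ be the corresponding class on $T^*U$. By \ref{step1}, both $\E_{P'}$ and the pullback of $\E_P$ satisfy \eqref{milnor} for the tautological function of $P\otimes K$ on $U$. The space $P\otimes K$ is ample on $X_K$, hence sufficient on $U$. The two classes are thus equal. Since $\E_{P'}$ satisfies \eqref{milnor} for $f$, so does $\E_P$. This completes the proof of Theorem \ref{class}.

\begin{cor}\label{funct} The class $\E(\F)$ is additive in distinguished triangles. It is compatible with enlarging $C$, with \'etale pullback, with base change in $S$ and in the perfect field $k$, and with change of $A$. If $S=\Spec\, k$ and $X'$ is a smooth $k$-scheme, then
$$
\E(\F\boxtimes\Lambda_{X'})=\E(\F)\times\E(\Lambda_{X'}).
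$$
\end{cor}

All but the last assertion follow from uniqueness. For the last one, we may assume that $X$ and $X'$ are affine, with ample spaces $P$ and $P'$. Then $P\oplus P'$ is sufficient for the product of $C$ and of the zero section of $T^*X'$. The two classes agree on its tautological function by \ref{ts}.

\begin{prop}\label{push} Let $g:Y\rightarrow X$ be a proper morphism of smooth $k$-schemes, and let $(\G,C)$ be admissible on $Y$. Consider the natural morphisms
$$
T^*Y\xleftarrow{a}Y\times_XT^*X\xrightarrow{b}T^*X .
$$
If $\dim a^{-1}(C)\leq\dim X$, then $\E(Rg_*\G)=b_*a^*\E(\G)$.
\end{prop}

Both classes are supported on $b(a^{-1}(C))$, which has dimension at most $\dim X$ and contains $SS(Rg_*\G)$. We may assume that $X$ is affine, with an ample space $P$. The inverse image of $a^{-1}(C)$ in $Y\times P$ has dimension at most $\dim P$. Hence $d(f_Pg)$ meets $C$ at finitely many points only. By base change along the section $df_P$, we have
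$$
(b_*a^*\E(\G),df_P)_x=\sum_{y\mapsto x}\Tr_{k(y)/k(x)}(\E(\G),d(f_Pg))_y .
$$
The right hand side is $e_x(Rg_*\G,f_P)$, by \eqref{milnor} and \ref{proper}. We conclude by \ref{univ}.

\section{Proof of Theorem \ref{main} \label{prf}}

\subsection{\label{loc}} Let $X\rightarrow S$ be as in Section \ref{cl}. Let $E$ be a vector bundle on $X$, let $C\subset E$ and $Z\subset X$ be closed, and let $\omega$ be a section of $E\setminus C$ over $X\setminus Z$. Omitting the twist $T$, we have maps of spectra
\begin{align*}
\fib\left(\Gamma(E)\rightarrow\Gamma(E\setminus C)\right)&\xleftarrow{\ \sim\ }\fib\left(\Gamma(X)\rightarrow\Gamma(E\setminus C)\right)\\
&\xrightarrow{\ \omega^*}\fib\left(\Gamma(X)\rightarrow\Gamma(X\setminus Z)\right).
\end{align*}
They define a homomorphism $\omega^*:H_C(E,T)\rightarrow H_Z(X,T)$. It commutes with base change, with \'etale pullback, and with pullback along $X$-morphisms between vector bundles, linear or not. It is the usual pullback when $\omega$ extends to $X$. After forgetting supports, it is the pullback $0^*$ along the zero section.

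Now let $E=T^*$, let $(\F,C)$ be admissible, and let $Z$ be proper over $S$. We define
$$
e_Z(\F,\omega)\in M(S)
$$
as the pushforward of $\omega^*\E(\F)$. Its formation commutes with base change in $S$.

For a microlocal datum, we let $\varepsilon_Z(\F,\omega)$ be the inverse of the second component of $e_Z(\F,\omega)$. As $A$ varies, these characters are compatible and define a character with values in $\Lambda^\times/\mu_{p^\infty}$. Property (1) follows from excision. Property (2) follows by taking $S=\Aff^1$, since $M(\Aff^1_k)=M(k)$. Property (4) is \eqref{milnor}.

\begin{rema} Assume that two forms $\omega$ and $\omega'$, regular at a rational point $x$, meet $C$ transversally at the same smooth point $c$ above $x$, where $C$ has dimension $n$. They define two isomorphisms from $T_xX$ to the normal space of $C$ at $c$. If $j$ is the ratio of their determinants, purity along $C$ gives $e_{\{x\}}(\F,\omega)=(1,\kappa_j)\,e_{\{x\}}(\F,\omega')$. Taking $\omega'=df$, this expresses the factor of a non closed form in terms of vanishing cycles.
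\end{rema}

\subsection{\label{delta}} For $X$ smooth and proper over $k$, let $I(X,\F)\in M(k)$ be the pushforward of $0^*\E(\F)$. By \ref{loc}, we have $I(X,\F)=e_Z(\F,\omega)$ for every microlocal datum on $X$. Property (3) thus follows if
$$
\Delta(X,\F)=I(X,\F)-[R\Gamma(X_{\bk},\F)]
$$
vanishes for projective $X$.

The element $\Delta(X,\F)$ is additive in $\F$, and it vanishes if $\dim X=0$. In the situation of Proposition \ref{push}, with $X$ proper, base change along the zero section gives
\begin{equation}\label{deltapush}
\Delta(X,Rg_*\G)=\Delta(Y,\G).
\end{equation}
This applies in particular to closed immersions. It is therefore enough to treat projective spaces.

\begin{prop}\label{fibr} Let $Y$ be smooth and proper of dimension $n$, and let $(\G,C)$ be admissible on $Y$, with $C$ containing the zero section. Let $g:Y\rightarrow\PP^1_k$ be a morphism and let $D=g^{-1}(\infty)$. Assume that $g$ is $C$-transversal outside a finite set $\Sigma$ disjoint from $D$, and that $\dim C|_D\leq n-1$. Then
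$$
\Delta(Y,\G)=\Delta(D,\G|_D)\cdot[R\Gamma(\PP^1_{\bk},\Lambda)].
$$
\end{prop}

We first prove that
\begin{equation}\label{pole}
e_D(\G,dg)=I(D,\G|_D)\cdot I(\PP^1,\Lambda).
\end{equation}
Let $Y_0=Y\setminus(\Sigma\cup g^{-1}(0))$. The function $z=1/g$ is smooth and $C$-transversal on $Y_0$. Consider the deformation to the normal cone
$$
\mathcal{Y}=\{(y,\zeta,\delta)\in Y_0\times\Aff^2\ :\ z(y)=\delta\zeta\}.
$$
It is smooth of relative dimension $n$ over the line $S$ with coordinate $\delta$. Its fibers are $Y_0$ for $\delta\neq0$, and $D\times\Aff^1$ for $\delta=0$. Let $r:\mathcal{Y}\rightarrow Y_0$ be the projection.

The map $r^*T^*Y_0\rightarrow T^*(\mathcal{Y}/S)$ is an isomorphism for $\delta\neq0$, and its kernel is spanned by $dz$ for $\delta=0$. It thus kills no nonzero element of $r^*C$. Consequently $r$ is $C$-transversal, and the image $\mathcal{C}$ of $r^*C$ is closed. The fiber of $\mathcal{C}$ at $\delta=0$ is the product of the image of $C|_D$ in $T^*D$ with the zero section of $T^*\Aff^1$, so it has dimension at most $n$. The pair $(r^*\G,\mathcal{C})$ is therefore admissible over $S$.

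The relative form $d(1/\zeta)$ avoids $\mathcal{C}$ outside $Z=\{\zeta=0\}=D\times S$. This is clear for $\delta=0$, and for $\delta\neq0$ the form equals $\delta\,dg$. We obtain an element $e_Z(r^*\G,d(1/\zeta))$ of $M(S)=M(k)$. Its value at $\delta=1$ is $e_D(\G,dg)$. By locality, its value at $\delta=0$ can be computed on $D\times\PP^1$, where $d(1/\zeta)$ avoids the singular support of $\G|_D\boxtimes\Lambda$ outside $\zeta=0$. This value is thus $I(D\times\PP^1,\G|_D\boxtimes\Lambda)$, and \eqref{pole} follows from \ref{funct}.

Let $m=\sum_{y\in\Sigma}\Tr_{k(y)/k}\,e_y(\G,g)$. Computing $I(Y,\G)$ with the form $dg$, we get
$$
I(Y,\G)=m+I(D,\G|_D)\cdot I(\PP^1,\Lambda).
$$
On the other hand, \ref{line} applied to $Rg_*\G$, together with \ref{proper}, gives
$$
[R\Gamma(Y_{\bk},\G)]=m+[R\Gamma(D_{\bk},\G)]\cdot[R\Gamma(\PP^1_{\bk},\Lambda)].
$$
Let us apply these two formulas to $Y=\PP^1$, $\G=\Lambda$ and $g=t+t^{-1}$. Here $D$ consists of two rational points, so that $\Delta(\PP^1,\Lambda)=2\Delta(\PP^1,\Lambda)$. Hence $I(\PP^1,\Lambda)=[R\Gamma(\PP^1_{\bk},\Lambda)]$. The proposition now follows by subtracting the two formulas.

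\subsection{} Let us prove that $\Delta(\PP^n,\F)=0$, by induction on $n\geq1$. If $k'$ is the perfect closure of $k(t)$, then $M(k)\rightarrow M(k')$ is injective. We may thus assume that $k$ is infinite.

Let $C$ be the union of $SS(\F)$ and of the zero section. Its projectivization $\PP(C)$ is a set of pairs $(x,H)$, where $H$ is a hyperplane through $x$, and it has dimension at most $n-1$. Let $L$ be a general pencil of hyperplanes, with axis $\Pi$; the axis is empty if $n=1$. On the variety of pencils, the condition $H\in L$ has codimension $n-1$ and the condition $x\in\Pi$ has codimension $2$. For $x\in H$, the two conditions together have codimension $n$. Hence:
\begin{itemize}
\item[(a)] only finitely many $(x,H)\in\PP(C)$ have $H\in L$, and none of these has $x\in\Pi$;
\item[(b)] $\dim C|_\Pi\leq n-2$.
\end{itemize}
By (b), each $n$-dimensional component of $C$ lies above at most one member of $L$. We can thus choose a rational member $D$ of $L$ which does not occur in (a) and satisfies $\dim C|_D\leq n-1$. We identify $L$ with $\PP^1$ so that $D$ corresponds to $\infty$.

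Let $Y\subset\PP^n\times L$ be the incidence variety, with projections $\pi:Y\rightarrow\PP^n$ and $g:Y\rightarrow L$. Thus $\pi$ is the blow-up along $\Pi$. The conormal line of $Y$ at $(x,H)$ is spanned by a vector $(\nu,\lambda)$, where $\nu\neq0$ is conormal to $H$ at $x$, and $\lambda$ vanishes exactly when $x\in\Pi$. In particular, the kernel of the cotangent map of $\pi$ is zero if $x\notin\Pi$, and is spanned by $\nu$ otherwise.

By (a), the morphism $\pi$ is $C$-transversal. Let $C_Y=\pi^\circ C$. Above $\Pi$, the set $C_Y$ has dimension at most $n-1$ by (b), and its inverse image in $Y\times_{\PP^n}T^*\PP^n$ has dimension at most $n$. Elsewhere both are isomorphic to an open subset of $C$. Hence $(\pi^*\F,C_Y)$ is admissible, and \eqref{deltapush} applies to $\pi$. The cone of $\F\rightarrow R\pi_*\pi^*\F$ is $\F|_\Pi(-1)[-2]$, so the induction hypothesis gives
$$
\Delta(Y,\pi^*\F)=\Delta(\PP^n,\F)+\Delta(\Pi,\F|_\Pi(-1))=\Delta(\PP^n,\F).
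$$
Finally, the description of the conormal line shows that $g$ is $C_Y$-transversal outside the finite set in (a). Its fiber at infinity is $D\simeq\PP^{n-1}$, and $\dim C_Y|_D\leq n-1$. Proposition \ref{fibr} and the induction hypothesis give $\Delta(Y,\pi^*\F)=0$. This completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{single} \label{prf2}}

Let $D$ be the zero locus of $\sigma$. On its complement we have $df=ds/\sigma^N$. By \ref{main}(3) and (4), it is enough to show that $e_D(\F,df)$ is divisible by $N/2$ in $M(k)$, since $N/2$ kills $A$.

Let $U=X\setminus\Sigma$, and let $E_1$ and $E_N$ be the total spaces of $L^{-1}$ and $L^{-N}$ over $U$. The section $df$ of $T^*U$ over $U\setminus D$ is the composition of the section $\sigma^{-1}$ of $E_1$ with
$$
E_1\xrightarrow{\ \mu\ }E_N\xrightarrow{\ ds\ }T^*U,
$$
where $\mu$ is the $N$-th power map. The inverse image of $SS(\F)$ by $ds$ is contained in the zero section $U$. By the naturality in \ref{loc}, it suffices to prove that the image of
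$$
\mu^*:H^n_U(E_N,\bM_n(\det T))\rightarrow H^n_U(E_1,\bM_n(\det T))
$$
consists of multiples of $N/2$, where $n=\dim X$.

A local trivialization of $L$ gives fiber coordinates $t$ on $E_1$ and $u$ on $E_N$, with $\mu^*u=t^N$. Since $N$ is even, the boundaries $\partial[u]$ glue to a Thom class $\theta$ in $H^1_U(E_N,\MW_1)$. By the Thom isomorphism, each element of the source of $\mu^*$ has the form $\beta\theta$, with $\beta$ in $H^{n-1}(U,\bM_{n-1}(\det T))$. We have $[t^N]=(N/2)h[t]$ by (\cite{Mo}, 3.14). The classes $h\,\partial[t]$ glue to a class $\theta'$ in $H^1_U(E_1,\MW_1)$, because $h\langle a\rangle=h$ for any unit $a$. Hence $\mu^*(\beta\theta)=(N/2)\beta\theta'$, as required.

\section{Proof of Theorem \ref{nogo} \label{prf3}}

Let $\zeta\neq1$ be an element of $\mu_{p^\infty}(R)$. We construct two sheaves on a surface whose local factors must agree, and whose global factors differ by $\zeta^{\pm4}$. This proves the theorem, since the group $\mu_{p^\infty}(R)$ is divisible.

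\subsection{} Let $\varphi=z+z^p+z^{p+1}$, so that $\varphi'=(1+z)^p$, and let $v=\varphi/z$. The elements $v$ and $1+z$ of the torsion free pro-$p$ group $1+zk[[z]]$ are linearly independent over $\mathbb{Z}_p$. Indeed, a relation would give a non trivial $\mathbb{F}_p$-linear relation between $dv/v$ and $dz/(1+z)$. But the first form is nonzero and regular at $z=-1$, since $v(-1)=1$, while the second has a pole there.

By Pontryagin duality, there is thus a continuous character
$$
\chi:k((z))^\times\rightarrow\mu_{p^\infty}(R),
$$
trivial on $k^\times z^{\mathbb{Z}}$, with $\chi(v)=1$ and $\chi(\varphi')=\zeta$. The character $\chi_1(a)=\chi(a\circ\varphi)$ is also trivial on $k^\times z^{\mathbb{Z}}$. By class field theory, $\chi$ and $\chi_1$ are the components at $0$ of rank one local systems on $\PP^1\setminus\{0\}$ whose stalks at $\infty$ are trivial Galois modules. Let $\Lc$ and $\Lc_1$ be their extensions by zero to $\PP^1$.

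On the henselization at $0$, we have $\varphi^*\Lc_1\simeq\Lc$ and $\varphi^*dz=\varphi'dz$. Hence $\Lc$ and $\Lc_1$ have the same Euler characteristic, and their local constants at $0$ for the form $dz$ differ by $\chi(\varphi')^{\pm1}=\zeta^{\pm1}$. Their other local constants agree. By the product formula \cite{La}, the values of $\varepsilon(\PP^1,\Lc)$ and $\varepsilon(\PP^1,\Lc_1)$ at the Frobenius differ by $\zeta^{\pm1}$.

\subsection{} Since $k$ is large, there is a smooth plane quartic $Q$ which meets a line in four distinct rational points $y_i$. It carries a regular $1$-form $\beta$ with simple zeros at the $y_i$ and no other zero. Let $X=\PP^1\times Q$, and let $\F$ and $\F_1$ be the pullbacks of $\Lc$ and $\Lc_1$. The Euler characteristic of $Q$ is $-4$. By the K\"unneth formula, the global factors of $\F$ and $\F_1$ differ by $\zeta^{\pm4}$.

The singular support of both sheaves is the union of the zero section and of the conormal bundle of $\{0\}\times Q$. The form $\omega=dz+\beta$ avoids it outside $\{\infty\}\times Q$ and the four points $(0,y_i)$. Both sheaves are trivial on a Nisnevich neighbourhood of $\{\infty\}\times Q$, so their local factors along this curve agree. At $x=(0,y_i)$, locality applied to $\varphi\times\mathrm{id}$ gives
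$$
\epsilon_x(\F_1,dz+\beta)=\epsilon_x(\F,(1+z^p)dz+\beta).
$$
It remains to identify the right hand side with $\epsilon_x(\F,dz+\beta)$.

\subsection{} Write $\beta=b\,dy$, for an \'etale coordinate $y$ near $y_i$. Let $U$ be an open neighbourhood of $x$ on which $1+b$ and $1+z$ are invertible, and on which $x$ is the only common zero of $z$ and $b$. Let us denote the form $a\,dz+c\,dy$ by $(a,c)$. It meets $SS(\F)$ exactly where $c=az=0$. Consider the chain
$$
(1,b),\quad (1+b^p,b),\quad (1+b^p,b-z),\quad (1+z^p,b-z),\quad (1+z^p,b),
$$
and join consecutive terms by linear homotopies.

Along each of these homotopies, $a$ does not vanish on the locus $c=0$. Indeed, on this locus $a$ equals $1$, $1+b^p$, $1+z^p$ and $1+z^p$ respectively. The equations $c=az=0$ thus force $z=0$, and then $b=0$. All four homotopies therefore avoid $SS(\F)$ over $U\setminus\{x\}$, and homotopy invariance gives the required equality.

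The product formula now implies that $\zeta^4$ belongs to $H$. This completes the proof of Theorem \ref{nogo}.

\end{document}
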